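# Deflated Newton Pursuit for Convex Polynomial Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimizing a convex polynomial to accuracy $\varepsilon$ requires $\Omega(\log\log(1/\varepsilon))$ arithmetic operations, by results of Renegar and Hochbaum. The general algorithms known to us either need about $\log(1/\varepsilon)$ operations or are exponential in the dimension. This paper closes the gap. For every fixed degree, a deflated Newton pursuit algorithm minimizes a convex polynomial in $n$ variables under $m$ linear inequalities with $\mathrm{poly}(n,m)\log\log(1/\varepsilon)$ arithmetic operations and linear programs. No strong convexity, strict complementarity or condition number is involved. With the recent strongly polynomial algorithms for linear programming, this determines the optimal dependence on the accuracy. It also shows that comparing the optimal values of two such programs exactly is polynomial-time equivalent to PosSLP.

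## 1. Introduction

Our subject is convex polynomial programming (CPP):

$$\min_x\ f(x)\quad\text{s.t.}\quad x\in P:=\{x\in\mathbb R^n: Ax\le b\},\tag{CPP}$$

where $A\in\mathbb R^{m\times n}$ and $b\in\mathbb R^m$ are arbitrary, and $f$ is a polynomial of degree at most $d$ that is convex on $\mathbb R^n$. The degree $d\ge2$ is fixed. We are given $H,R\ge1$ such that the coefficients of $f$ lie in $[-H,H]$ and some minimizer lies in $[-R,R]^n$. For $0<\varepsilon\le1/4$, an *$\varepsilon$-solution* is a point of $P$ whose value is within $\varepsilon$ of the optimum.

We also treat separable polynomials whose summands are convex only on the feasible range. Examples include convex cost flows, resource allocation, traffic equilibria with polynomial latencies, and $\ell_p$ regression for a fixed integer $p$. Throughout, the operations $+,-,\times,/$ and comparisons have unit cost.

### 1.1. Algorithms in the arithmetic model

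For linear and some quadratic objectives, the number of operations need not depend on $\varepsilon$. Végh [1] proved this for separable quadratic flows, and Cui, Li and Miao [2] extended it to constraint matrices with small integer entries. Two recent preprints [3, 4] give strongly polynomial algorithms for all linear programs (LPs).

For higher degrees some dependence is unavoidable. Renegar [5] showed that approximating a root of a polynomial takes $\Omega(\log\log(R/\varepsilon))$ operations, and Hochbaum [6] transferred this bound to separable convex minimization. The upper bounds fall into two groups, summarized in Table 1. Cutting-plane methods [7] and scaling methods [6, 8] are polynomial in the dimension, but their bounds grow at least linearly in $\log(1/\varepsilon)$. Algebraic methods [9] attain the double logarithm, but are exponential in the dimension. Both advantages have been combined for special problems, such as a quadratic function over a ball [10].

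**Table 1.** Operation counts for fixed degree, where $\Lambda=\log(HR/\varepsilon)$.

| Ref. | Objective | Dependence on $n,m$ | Dependence on $\Lambda$ |
|---|---|---|---|
| [3, 4] | linear | polynomial | none |
| [1, 2] | separable convex quadratic, restricted $A$ | polynomial | none |
| [6, 8] | separable convex, restricted $A$ | polynomial | at least $\Lambda$ |
| [7, 11] | convex polynomial | polynomial | at least $\Lambda$ |
| [9] | polynomial | exponential | $\log\Lambda$ |
| [5, 6] | lower bound | | $\Omega(\log\Lambda)$ |
| This paper | convex polynomial | polynomial | $\log\Lambda$ |

The gap matters for exact computation. Slot, Steurer and Wiedmer [11] proved that (CPP) with rational data can be solved approximately in polynomial time, which leaves the exact problem open. The standard separation bounds for optimal values are doubly exponentially small, so they lead to exponential time for a method whose cost is $\log(1/\varepsilon)$.

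Our starting point is the gradient projection Newton pursuit of Zhou [12] for sparse optimization. There, a first-order step guarantees global convergence, thresholding proposes a support, and a Newton step on that support is kept only if it passes a descent test. Quadratic convergence sets in once the support is identified, provided the objective is restricted strongly convex. For (CPP), the Hessian may be singular or nearly so at the minimizer, and the active constraints may not be identifiable until the last digit. The same design can be adapted to overcome both difficulties.

### 1.2. Contributions

We develop a deflated Newton pursuit (DNP) algorithm with the following properties.

**I. Optimal dependence on the accuracy.** DNP finds an $\varepsilon$-solution with $(n+m)^{O(1)}\log\log(HR/\varepsilon)$ arithmetic operations and LPs of polynomial size (Theorem 3.1 and Corollary 3.1). This statement is unconditional. By [3, 4], the same bound holds for arithmetic operations alone. Unconstrained problems need no general LP solver.

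**II. No regularity assumptions.** A volume argument shows that, away from a few scales, $f$ is close to a quasi-homogeneous polynomial centred at the minimizer, up to an affine term. Euler's identity then locates the centre in all degenerate directions by linear least squares. A second counting argument shows that the guessed support can be harmful at only a few scales.

**III. The complexity of exact comparison.** PosSLP [13] asks whether a straight-line program over $+,-,\times$, started from $1$, computes a positive integer. Using [3, 4], we show that exact versions of (CPP) lie in $\mathrm P^{\mathrm{PosSLP}}$. Comparing two optimal values is PosSLP-hard already for quartics (Theorem 4.1).

Several ingredients have precedents:

- The gauges of Section 2 are those of Bruna, Nagel and Wainger [14]. Lemma 3.4 is a finite-scale counterpart of Schulz's normal form [15].
- The basis exchanges of Lemma 2.2 follow the construction of barycentric spanners [16].
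- The slack widths $w_i$ are the max central path of [17]. Counting exceptional scales goes back to Vavasis and Ye [18].
- Deflation is a classical remedy for singular roots [19]. Squaring a parameter on success and taking its root on failure is Abbott's rule [20].
- Newton's method was used to place decision problems in $\mathrm P^{\mathrm{PosSLP}}$ in [13, 21].

### 1.3. Organization and notation

Section 2 describes the local geometry of $f$. Section 3 presents DNP, proves its global and quadratic convergence, and applies it to separable problems. Section 4 treats exact decision problems, and Section 5 concludes.

For a vector, matrix or polynomial, $|\cdot|$ is the largest absolute value of an entry or coefficient. For a polynomial $p$, we write $[p]$ for the largest absolute value of a coefficient of degree at least two, and $\partial_up:=\langle u,\nabla p\rangle$. An affine vector field $X(y)=\Theta y-v$ acts by $Xp:=\langle X,\nabla p\rangle$, and $|X|:=\max\{|\Theta|,|v|\}$. Logarithms have base two.

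The letter $c$ denotes positive constants that depend only on $d$ and may change from line to line. If $\deg p\le d$, then

$$|p|\le c\sup_{y\in[0,1]^n}|p(y)|,\qquad |p(y)|\le (n+1)^d\max\{1,|y|\}^d\,|p|.\tag{1.1}$$

The first bound follows from the equivalence of norms, since a monomial involves at most $d$ variables and the others can be set to zero.

Put $B:=n+m+1$. Given a parameter $K\ge B$, the relation $\alpha\lesssim\alpha'$ means $\alpha\le K^c\alpha'$. The algorithm uses an integer $C=C(d)$, chosen last and larger than all these exponents. Neither $c$ nor $\lesssim$ depends on $C$, whereas $O(\cdot)$ may.

## 2. Preliminaries

The following result is used as a black box, and only to convert LP calls into arithmetic operations.

**Theorem 2.1** ([3, 4]). *A linear program can be solved, or found infeasible or unbounded, with a number of arithmetic operations and comparisons polynomial in the numbers of its variables and constraints.*

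We first normalize (CPP). Replacing $f(x)$ by $f(Rx)/(HR^d)$, and rescaling $P$ and $\varepsilon$ accordingly, we may assume $H=R=1$. We then add $\frac{\varepsilon}{2n}\sum_jx_j^2$ to $f$. An $\varepsilon/2$-solution of the new problem is an $\varepsilon$-solution of the old one.

From now on $f$ is the new objective, $x^*$ its unique minimizer over $P$, and $f^*:=f(x^*)$. Put

$$s(x):=b-Ax,\qquad \mathcal L(\mu):=\{x\in P: f(x)\le f^*+\mu\},$$

$$D_x(h):=f(x+h)-f(x)-\langle\nabla f(x),h\rangle=\sum_{k=2}^d f_k(x;h),$$

where $f_k(x;h)$ is homogeneous of degree $k$ in $h$. Fix multipliers $z^*\ge0$ with $\nabla f(x^*)+A^\top z^*=0$ and $\langle z^*,s(x^*)\rangle=0$. Then

$$f(x)-f^*=D_{x^*}(x-x^*)+\langle z^*,s(x)\rangle,\tag{2.1}$$

and both terms are nonnegative on $P$.

**Definition 2.1** (Gauges and frames). For $\mu>0$, let

$$\|h\|_{x,\mu}:=\max_{2\le k\le d}\big(|f_k(x;h)|/\mu\big)^{1/k},\qquad \|h\|_\mu:=\|h\|_{x^*,\mu}.$$

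A matrix $V\in\mathbb R^{n\times n}$ is an *$r$-frame at $\mu$* if $|y|/r\le\|Vy\|_\mu\le r|y|$ for all $y$.

Each gauge is absolutely homogeneous and positive away from zero. The condition $\|h\|_{x,\mu}\le1$ can be tested without roots. Multiplying or dividing $\mu$ by $\sigma\ge1$ changes a gauge by a factor of at most $\sqrt\sigma$.

**Lemma 2.1.** *There is $c_0=c_0(d)\ge1$ with the following properties.*

1. *If $\rho=\|h\|_{x,\mu}$, then $c_0^{-1}\min\{\rho^2,\rho^d\}\le D_x(h)/\mu\le c_0\max\{\rho^2,\rho^d\}$.*
2. *Each gauge is within a factor $c_0$ of a norm.*
3. *If $x\in\mathcal L(\mu)$, then $\|x-x^*\|_\mu\le c_0$, and $\|\cdot\|_{x,\mu}$ is within a factor $c_0$ of $\|\cdot\|_\mu$.*

*Proof.* 1) We have $|f_k(x;h)|\le\mu\rho^k$, with equality for some $k$. This gives the upper bound. By convexity, $t\mapsto D_x(th)$ is nonnegative and nondecreasing on $[0,1]$. Hence (1.1) gives $\max_k|f_k(x;h)|\le cD_x(h)$, and the lower bound follows.

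2) The set $\{h:D_x(h)+D_x(-h)\le\mu\}$ is convex and symmetric. By 1), it lies between two constant multiples of the unit ball of the gauge.

3) The first claim follows from (2.1) and 1). Now take any $x,x'$ with $\|x'-x\|_{x,\mu}\le c$, and let $\|h\|_{x,\mu}\le1$. By 1) and 2), the polynomial $t\mapsto D_x(x'-x+th)$ is bounded by $c\mu$ on $[0,1]$. For $k\ge2$, its coefficient of $t^k$ is $f_k(x';h)$. Thus $\|\cdot\|_{x',\mu}\le c\|\cdot\|_{x,\mu}$. In particular $\|x-x'\|_{x',\mu}\le c$, so the roles of the two points can be exchanged. Apply this to $x^*$ and a point of $\mathcal L(\mu)$. ∎

A poor frame can be improved at a cost that depends only on its quality measured in powers of $K$.

**Lemma 2.2.** *There is an integer $a=a(d)$ with the following property. Given $x\in\mathcal L(\mu)$, $K\ge B$ and a $K^q$-frame at $\mu$, where $q\ge1$, one can compute a $K^a$-frame at $\mu$ in $qB^{O(1)}$ operations.*

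*Proof.* By Lemma 2.1 3), we may work with $\|\cdot\|:=\|\cdot\|_{x,\mu}$. Divide $V$ by $K$ until every column has gauge at most one. This takes $O(q)$ rounds. Then $\|Vy\|\lesssim|y|$ by Lemma 2.1 2). Let $g(y):=D_x(Vy)/\mu$. We claim that

$$\|Vu\|^d\lesssim|\partial_ug|\lesssim\|Vu\|\qquad\text{whenever }|u|=1.\tag{2.2}$$

For $y\in[0,1]^n$, the polynomial $t\mapsto g(y+tu/\|Vu\|)$ is $\lesssim1$ on $[0,1]$. So is its linear coefficient $\partial_ug(y)/\|Vu\|$, and (1.1) gives the upper bound. For the lower bound, use $\|Vu\|\lesssim1$ and Lemma 2.1 1):

$$\|Vu\|^d\lesssim g(u)=\int_0^1\partial_ug(tu)\,dt\lesssim|\partial_ug|.$$

For each $i$, minimize the Euclidean norm of the coefficients of $\partial_ug$ subject to $u_i=1$. This is a least squares problem. Let $(i,u)$ be the best pair. Then $|u|=1$, since otherwise rescaling $u$ would give a better pair.

If $\|KVu\|\le1$, replace column $i$ of $V$ by $KVu$ and repeat with the new $g$. Otherwise stop. On stopping, (2.2) gives, for every $|y|=1$,

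$$\|Vy\|\gtrsim|\partial_yg|\gtrsim|\partial_ug|\gtrsim K^{-d}.$$

Hence $V$ is a $K^a$-frame, with $a$ independent of $q$.

Each replacement multiplies $|\det V|$ by $K$. The columns always have gauge at most one, so their coordinates in the starting basis are at most $K^{O(q)}$. There are therefore $O(nq)$ replacements. ∎

We enlarge $a$ so that $2^a\ge2c_0$. To handle the constraints, define the *slack widths*

$$w_i(\mu):=\max\{s_i(x):x\in\mathcal L(\mu)\}.$$

Each $w_i$ is nonnegative, nondecreasing and concave. Hence $w_i(\mu)/\mu$ is nonincreasing, and $w_i$ is either identically zero or positive for all $\mu>0$. By (2.1),

$$s_i(x^*)\le w_i(\mu),\qquad z_i^*w_i(\mu)\le\mu.\tag{2.3}$$

**Definition 2.2** (Models). Let $x\in\mathcal L(\mu)$. A *$K$-model at $(x,\mu)$* is a triple $(V,Q,\hat w)$, where $V$ is a $K^a$-frame at $\mu$ and

$$Q:=\{x'\in P:\ |V^{-1}(x'-x)|\le K^{2a},\ \langle\nabla f(x),x'-x\rangle\le\mu\},\qquad \hat w_i:=\max_Q s_i.$$

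For $x'\in P$, put $\mathrm{gap}_Q(x'):=\max_{x''\in Q}\langle\nabla f(x'),x'-x''\rangle$.

Each $\hat w_i$, and each value of $\mathrm{gap}_Q$, is computed by one LP.

**Lemma 2.3.** *There is an integer $\beta=\beta(d)\ge1$ such that every $K$-model satisfies:*

1. *$|D_x(\gamma(x'-x))|\le\gamma^2K^\beta\mu$ for $x'\in Q$ and $\gamma\in[0,1]$;*
2. *$\mathcal L(\mu)\subseteq Q\subseteq\mathcal L(K^\beta\mu)$ and $w_i(\mu)\le\hat w_i\le K^\beta w_i(\mu)$;*
3. *$f(x')-f^*\le\mathrm{gap}_Q(x')$ for $x'\in P$.*

*Proof.* If $x'\in Q$, then $\|x'-x\|_{x,\mu}\lesssim1$, so $|f_k(x;x'-x)|\lesssim\mu$. This gives 1), and also $f(x')-f^*\le2\mu+D_x(x'-x)\lesssim\mu$.

If $x'\in\mathcal L(\mu)$, then $|V^{-1}(x'-x)|\le2c_0K^a\le K^{2a}$ by Lemma 2.1 3). Moreover, $\langle\nabla f(x),x'-x\rangle\le f(x')-f(x)\le\mu$. This proves the inclusions in 2). The bounds on $\hat w_i$ follow because $w_i(\mu)/\mu$ is nonincreasing. Finally, 3) follows from convexity and $x^*\in Q$. ∎

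## 3. Deflated Newton Pursuit

DNP maintains a feasible point $x$, a certified bound $\mu$ on its optimality gap, and a level $j$. Put $K_j:=B^{n2^j}$. These numbers are obtained by squaring and are stored, so no root is ever taken.

---

**Algorithm 1. DNP: Deflated Newton Pursuit**

Find $x\in P$ with $|x|\le1$. Set $\mu=3(n+1)^d$ and $j=0$.

**While** $\mu>\varepsilon/2$, put $K=K_j$, $\tau=K^{-C}$, $\delta=\tau^{3d}$, and do the following.

*Thresholding.* Compute $K$-models $(V,Q,\hat w)$ at $(x,\mu)$ and $(V',Q',\hat w')$ at $(x,\mu/\tau^2)$. Set

$$S=\{i:\hat w_i\le\tau\hat w_i'\},\qquad \phi(y)=f(x+Vy)/\mu.\tag{3.1}$$

*Deflation.* Find the field $X(y)=\Theta y-v$ that minimizes the sum of the squares of all entries and coefficients of

$$\big(\Theta,\ v,\ \delta^{-1}(X\phi-\phi)_{\ge2}\big),\tag{3.2}$$

where the subscript deletes the affine terms. If $\Theta$ is invertible, set $\bar y=\Theta^{-1}v$.

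*Newton pursuit.* If $\bar y$ is defined, look for $(y,z)$ satisfying the following linear inequalities, in which $x^+=x+Vy$:

$$
\begin{aligned}
&x^+\in Q,\qquad z\ge0,\qquad [\partial_{y-\bar y}\phi]\le\tau^2,\\
&\big|\nabla\phi(\bar y)+\nabla^2\phi(\bar y)(y-\bar y)+V^\top A^\top z/\mu\big|\le\tau^2,\\
&s_i(x^+)\le\tau^2\hat w_i,\quad \hat w_iz_i\le K^\beta\mu\quad(i\in S),\\
&\hat w_iz_i\le\tau^2K^\beta\mu\quad(i\notin S).
\end{aligned}\tag{3.3}
$$

*Acceptance.* If a solution was found and $\mathrm{gap}_Q(x^+)\le\tau\mu$, replace $(x,\mu,j)$ by $(x^+,\tau\mu,j+1)$.

*Rejection.* Otherwise, if $j>0$, decrease $j$ by one. If instead $j=0$, repeat the following *gradient step* until $\mu$ has been multiplied by at most $\tau$. Compute a $B$-model at $(x,\mu)$, let $x'$ minimize $\langle\nabla f(x),\cdot\rangle$ over its polytope, and set

$$x\leftarrow x+\gamma(x'-x),\qquad\mu\leftarrow(1-\gamma/2)\mu,\qquad\gamma:=B^{-\beta}/2.\tag{3.4}$$

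**Output** $x$.

---

The method has two components.

I) The gradient steps always make progress, but only at a linear rate.

II) The Newton pursuit guesses the active set $S$ and linearizes the optimality conditions at $\bar y$. The constraint on $[\partial_{y-\bar y}\phi]$ restricts the step to directions along which the Hessian is almost constant.

**Remark 3.1.** If $\phi(y)=(y-y^*)^4$, an ordinary Newton step only multiplies the error by $2/3$. However, the equation $(X\phi-\phi)_{\ge2}=0$ forces $X(y)=(y-y^*)/4$, whose zero is $y^*$. Problem (3.2) does the same when the multiplicities and the degenerate directions are unknown.

### 3.1. Global convergence

**Lemma 3.1.** *The relation $x\in\mathcal L(\mu)$ holds throughout Algorithm 1. The initialization costs $B^{O(1)}\log\log(1/\varepsilon)$ operations and one LP. Each iteration costs $B^{O(1)}$ operations and LPs, each LP having size $B^{O(1)}$.*

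*Proof.* The relation holds initially by (1.1) and the normalization. Acceptance preserves it by Lemma 2.3 3). In a gradient step the polytope contains $x^*$, so $\langle\nabla f(x),x'-x\rangle\le f^*-f(x)$. By Lemma 2.3 1), the new gap is at most

$$(1-\gamma)\mu+\gamma^2B^\beta\mu=(1-\gamma/2)\mu.$$

At level zero $\tau=B^{-Cn}$, so a rejection triggers $B^{O(1)}$ gradient steps.

It remains to supply the frames. Initially $f_2(x;h)\ge\varepsilon|h|^2/(2n)$, so the identity is a $(B/\varepsilon)^{O(1)}$-frame. Let $J$ be the first index with $K_J\ge B/\varepsilon$. Apply Lemma 2.2 successively with $K_J,K_{J-1},\dots,K_0$. Each call has $q=O(1)$, and $J=O(\log\log(1/\varepsilon))$.

Afterwards, every frame is computed from the preceding one. Between two requests, $\mu$ changes by a factor $K^{O(1)}$ and $\log K$ by a factor of at most two, so again $q=O(1)$. The only exception occurs on passing between $K_0$ and $B$, where $q=O(n)$. All the remaining computations have polynomial size because $d$ is fixed. ∎

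### 3.2. Quadratic convergence away from a few scales

Consecutive acceptances square $\tau$, which is quadratic convergence. The task is thus to bound the number of rejections. Write $\mu=2^{-\lambda}$ and define

$$\Phi(\lambda):=\inf\Big\{\sum_{i=1}^n\log\|v_i\|_{2^{-\lambda}}:\ |\det(v_1,\dots,v_n)|=1\Big\}.$$

Then $2^{-\Phi(\lambda)}$ is the largest determinant of $n$ vectors of gauge at most one. The function $\Phi$ is nondecreasing and $n/2$-Lipschitz. Let $\bar\Phi$ be its convex envelope.

**Lemma 3.2.** *For any two values of $\lambda$, a single basis attains both infima within $cn\log B$. Moreover, $\Phi-cn\log B\le\bar\Phi\le\Phi$, and the slopes of $\bar\Phi$ lie in $[0,n/2]$.*

*Proof.* By Lemma 2.1 2) and John's theorem, each of the two gauges is within a factor $c\sqrt n$ of a Euclidean norm. Two Euclidean norms have a common orthogonal basis, which we scale to have determinant $\pm1$. By Hadamard's inequality, it minimizes the product of the lengths for both norms. This proves the first claim.

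For fixed $v\ne0$, the function $\lambda\mapsto\log\|v\|_{2^{-\lambda}}$ is a maximum of affine functions. Evaluating the common basis at an intermediate $\lambda$ therefore shows that $\Phi$ exceeds each of its chords by at most $cn\log B$. In one dimension the convex envelope is the infimum of the chords, which gives the second claim. The slope bounds follow because $\bar\Phi$ is convex and $\Phi-\bar\Phi$ is bounded. ∎

In the rest of this subsection, $K\ge B^n$, $\tau=K^{-C}$, $\delta=\tau^{3d}$ and $T:=d!\,\log(1/\delta)$. For each $i$ with $w_i\not\equiv0$, consider the two *ratios*

$$\mu\mapsto s_i(x^*)/w_i(\mu),\qquad\mu\mapsto z_i^*w_i(\mu)/\mu.\tag{3.5}$$

By (2.3), they take values in $[0,1]$. Neither decreases when $\mu$ decreases.

**Definition 3.1.** The scale $\mu=2^{-\lambda}$ is *$K$-regular* if the following hold.

- (R1) $\bar\Phi(\lambda+T)+\bar\Phi(\lambda-T)-2\bar\Phi(\lambda)\le\log K$.
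- (R2) Every ratio $r$ in (3.5) with $r(\mu)\ge K\,r(\mu/\tau^2)$ satisfies $r(\mu)\le\tau^2$.

**Lemma 3.3.** *Suppose that none of $\mu_1,\dots,\mu_N$ is $K$-regular and that $\mu_{k+1}\le2^{-2T}\mu_k$ for all $k<N$. Then $N=O(n+m)$.*

*Proof.* The second difference in (R1) is at most $T$ times the increase in the slope of $\bar\Phi$ on $(\lambda-T,\lambda+T)$. These intervals are disjoint. Hence at most $nT/(2\log K)=O(n)$ of the scales violate (R1).

Suppose that $\mu_k>\mu_l$ violate (R2) for the same ratio $r$. Since $\mu_l/\tau^2\le\mu_k$, we have $r(\mu_l)\ge K\,r(\mu_k)$. Both values lie in $(K^{-2C},1]$. So each of the at most $2m$ ratios accounts for at most $2C$ scales. ∎

We next show that the Newton pursuit succeeds at every regular scale. Given weights $\theta_1,\dots,\theta_n$, the *weight* of the monomial $\xi^\alpha$ is $\langle\theta,\alpha\rangle$.

**Lemma 3.4** (Normal form). *Under (R1), there are a $K^c$-frame $U$ at $\mu$ and weights $\theta_i\in\{1/2,1/3,\dots,1/d\}$ such that*

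$$g(\xi):=D_{x^*}(U\xi)/\mu=F(\xi)+E(\xi),\qquad|F|\lesssim1,\qquad|E|\lesssim\delta,$$

*where every monomial of $F$ has weight one.*

*Proof.* Let $v_1,\dots,v_n$ be the basis of Lemma 3.2 for $\lambda-T$ and $\lambda+T$, and put $\ell_i(t):=\log\|v_i\|_{2^{-t}}$. Convexity of $\ell_i$, Lemma 3.2, (R1) and $K\ge B^n$ give

$$2\Phi(\lambda)\le2\sum_i\ell_i(\lambda)\le\sum_i\big(\ell_i(\lambda+T)+\ell_i(\lambda-T)\big)\le2\Phi(\lambda)+c\log K.\tag{3.6}$$

Let $U$ have columns $u_i:=v_i/\|v_i\|_\mu$. By (3.6), $|\det U|\gtrsim2^{-\Phi(\lambda)}$. Cramer's rule then gives $|U^{-1}h|\lesssim1$ whenever $\|h\|_\mu\le1$. Together with Lemma 2.1 2), this shows that $U$ is a $K^c$-frame.

Set $\theta_i:=1/k$, where $k$ attains the maximum defining $\|v_i\|_\mu$. The numbers $\ell_i(\lambda\pm T)-\ell_i(\lambda)\mp\theta_iT$ are nonnegative, and by (3.6) their sum is at most $c\log K$. Thus

$$\|\sigma^{\theta_i}u_i\|_{\sigma\mu}\lesssim1\qquad\text{for }\sigma=2^{T}\text{ and }\sigma=2^{-T}.$$

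By Lemma 2.1, $0\le g(\sigma^{\theta_1}\xi_1,\dots,\sigma^{\theta_n}\xi_n)\lesssim\sigma$ on the unit cube. Applying (1.1) for both values of $\sigma$, the coefficient $g_\alpha$ of $\xi^\alpha$ satisfies

$$|g_\alpha|\lesssim2^{-T|\langle\theta,\alpha\rangle-1|}.$$

Every weight is a multiple of $1/d!$, and $2^{-T/d!}=\delta$. This proves the lemma. ∎

The algorithm knows neither $U$ nor the weights. The next lemma shows that it does not need them.

**Lemma 3.5** (Deflation). *Consider an iteration in which (R1) holds, and put $y^*:=V^{-1}(x^*-x)$. Then $\Theta$ is invertible, $|\bar y|\lesssim1$, and $[\partial_{y^*-\bar y}\phi]\lesssim\tau^3$.*

*Proof.* Change coordinates to $\xi=U^{-1}V(y-y^*)$. This map and its inverse have entries $\lesssim1$. They therefore change the norms of affine fields, and the seminorm $[\cdot]$, by factors $\lesssim1$. In the new coordinates $\phi$ equals $g$ plus an affine function, and affine fields map affine functions to affine functions. So we may work with $g=F+E$.

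The Euler field $X_0=\sum_i\theta_i\xi_i\partial_i$ satisfies $X_0F=F$, whence $[X_0g-g]\lesssim\delta$. Comparing the minimizer $X$ of (3.2) with $X_0$ gives

$$|X|\lesssim1,\qquad[Xg-g]\lesssim\delta,\qquad[(X-X_0)F]\lesssim\delta.\tag{3.7}$$

Let $I:=\{i:\theta_i=1/2\}$. We proceed in four steps.

*Step 1: if $e$ is supported on $I$ and $|e|\le1$, then $[\partial_eg]\lesssim\tau^3$.* The polynomial $\partial_e^2F$ has weight zero, so it is constant. Convexity of $g$ therefore gives

$$0\preceq\nabla^2g(\xi+te)=\nabla^2F(\xi)+t\,\nabla^2\partial_eF(\xi)+\nabla^2E(\xi+te).$$

Take $|\xi|\le1$ and $t=\pm\delta^{-1/d}=\pm\tau^{-3}$. The first and last terms on the right have norm $\lesssim1$. Using both signs yields $|\nabla^2\partial_eF(\xi)|\lesssim\tau^3$. The claim follows from (1.1) and $|E|\lesssim\delta$.

*Step 2: fields of nonzero degree cannot preserve $F$.* Give $\xi_j\partial_i$ the degree $\theta_j-\theta_i$, and $\partial_i$ the degree $-\theta_i$. Let $Z$ be an affine field whose terms all have the same degree $\rho\ne0$. We claim that

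$$|Z|\lesssim|ZF|.\tag{3.8}$$

Assume $|Z|=1$. The field shifts weights by $\rho$, and affine monomials have at most $d$ distinct weights. Hence $Z^d$ annihilates affine functions, and every integral curve $\xi(t)$ of $Z$ is polynomial of degree less than $d$. Choose its initial point $\xi_0$, among the origin and the coordinate vectors, so that $|Z(\xi_0)|\ge1/2$.

By Lemma 2.1 1), $g(\xi)\gtrsim|\xi|^2$ for $|\xi|\ge1$. So there is $r$ with $1<r\lesssim1$ such that $g(\xi)\ge g(\xi_0)+2$ whenever $|\xi|=r$. For large $C$, we also have $|E(\xi)|\le1/2$ whenever $|\xi|\le r$.

If the curve stays in this cube during $[0,t_0]$, then (1.1), applied to its linear coefficient, gives $t_0|Z(\xi_0)|\le cr$. The curve therefore first reaches the boundary at a time $t_0\lesssim1$. Consequently,

$$1\le F(\xi(t_0))-F(\xi_0)=\int_0^{t_0}(ZF)(\xi(t))\,dt\lesssim|ZF|,$$

which proves (3.8).

*Step 3: the shape of $X$.* Split $X-X_0=\sum_\rho Z_\rho$ by degree. Then $Z_\rho F$ is the part of $(X-X_0)F$ of weight $1+\rho$. The least possible degree is $-1/2$, and it occurs only for the fields $\partial_i$ with $i\in I$.

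If $\rho>-1/2$, then $Z_\rho F$ has weight greater than $1/2$ and contains no affine terms. By (3.7) and (3.8), $|Z_\rho|\lesssim\delta$ for every $\rho\notin\{0,-1/2\}$. Writing $X(\xi)=M\xi+p$, we obtain

$$|M-M_0|+|p-p_0|\lesssim\delta,\tag{3.9}$$

where $M_0$ is block diagonal with respect to the weights and $p_0$ is supported on $I$.

*Step 4: the zero of $X$.* Let $\psi(\xi):=\langle M\xi,\nabla g(\xi)\rangle-g(\xi)$. This polynomial has no affine terms, so (3.7), (3.9) and Step 1 give $|\psi|\lesssim\tau^3$.

For a Euclidean unit vector $u$, let $\xi$ maximize $\langle u,\cdot\rangle$ over $\{g\le1\}$. Then $|\xi|\lesssim1$, $g(\xi)=1$, and $\nabla g(\xi)=\nu u$ with $0\le\nu\lesssim1$. For large $C$,

$$\nu\langle M^\top u,\xi\rangle=1+\psi(\xi)\ge1/2.$$

Thus $|M^\top u|\gtrsim1$ for all such $u$. Hence $M$ is invertible with $|M^{-1}|\lesssim1$, and by (3.9) the same holds for $M_0$.

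The zero $\bar\xi=-M^{-1}p$ of $X$ satisfies $|\bar\xi|\lesssim1$. It is within $\lesssim\delta$ of $-M_0^{-1}p_0$, which is supported on $I$. Step 1 now gives $[\partial_{\bar\xi}\,g]\lesssim\tau^3$. Returning to the coordinates $y$ proves the lemma. ∎

**Lemma 3.6.** *If $\mu$ is $K$-regular at the start of an iteration, then the Newton pursuit is accepted.*

*Proof.* Lemma 3.5 provides $\bar y$. For $|y|\lesssim1$, put $e=y-\bar y$. Then

$$\big|\nabla\phi(y)-\nabla\phi(\bar y)-\nabla^2\phi(\bar y)e\big|
=\Big|\int_0^1\big(\nabla\partial_e\phi(\bar y+te)-\nabla\partial_e\phi(\bar y)\big)dt\Big|
\lesssim[\partial_e\phi],\tag{3.10}$$

because the affine terms of $\partial_e\phi$ cancel.

We first check that $(y^*,z^*)$ satisfies (3.3). For large $C$, the first two lines follow from $x^*\in Q$, Lemma 3.5, (3.10) and the optimality conditions. The other constraints are trivial when $w_i\equiv0$. For the remaining indices, take $C\ge\beta+1$ and use Lemma 2.3 2).

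- If $i\in S$, then $w_i(\mu)\le\tau K^\beta w_i(\mu/\tau^2)\le w_i(\mu/\tau^2)/K$. Condition (R2) for the first ratio gives $s_i(x^*)\le\tau^2w_i(\mu)\le\tau^2\hat w_i$. Also $\hat w_iz_i^*\le K^\beta\mu$ by (2.3).
- If $i\notin S$, then $w_i(\mu)>\tau K^{-\beta}w_i(\mu/\tau^2)$. The second ratio therefore satisfies $r(\mu)\ge\tau^{-1}K^{-\beta}r(\mu/\tau^2)\ge K\,r(\mu/\tau^2)$. Condition (R2) gives $z_i^*w_i(\mu)\le\tau^2\mu$, so $\hat w_iz_i^*\le\tau^2K^\beta\mu$.

Now let $(y,z)$ be any solution of (3.3). Then $z_is_i(x^+)\le\tau^2K^\beta\mu$ for every $i$. By (3.10), the residual $\eta:=\nabla\phi(y)+V^\top A^\top z/\mu$ satisfies $|\eta|\lesssim\tau^2$. For $x''=x+Vy''\in Q$,

$$\langle\nabla f(x^+),x^+-x''\rangle=\mu\langle\eta,y-y''\rangle+\langle z,s(x^+)-s(x'')\rangle\lesssim\tau^2\mu.$$

For large $C$ this is at most $\tau\mu$, so the step is accepted. ∎

**Theorem 3.1.** *For fixed $d$, DNP finds an $\varepsilon$-solution of (CPP) in $O((n+m)\log\log(HR/\varepsilon))$ iterations. It uses*

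$$(n+m+1)^{O(1)}\log\log(HR/\varepsilon)$$

*arithmetic operations and LPs, each LP having size $(n+m+1)^{O(1)}$. By Theorem 2.1, the same bound holds for arithmetic operations alone.*

*Proof.* We work with the normalized problem. An acceptance with $K_j\ge6(n+1)^d/\varepsilon$ ends the run. Hence only $O(\log\log(1/\varepsilon))$ levels are visited.

Fix a level $j$ and its parameters $K,\tau,T$. Between two rejections at this level, $\mu$ is multiplied by at most $\tau^{1/2}$. For $j>0$, this is because the algorithm must return through an acceptance at level $j-1$. For $j=0$, it is ensured by the gradient steps.

By Lemma 3.6, no rejection occurs at a $K$-regular scale. Since $2^{-2T}=\tau^{6d\cdot d!}$, taking every $(12d\cdot d!)$-th rejection gives a sequence to which Lemma 3.3 applies. Thus each level has $O(n+m)$ rejections.

Every acceptance raises the level by one, and every rejection lowers it by at most one. So the number of acceptances is at most the number of rejections plus the number of levels. Lemma 3.1 gives correctness and the cost. Undoing the normalization replaces $\varepsilon$ by $\varepsilon/(HR^d)$. ∎

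**Remark 3.2.** The dependence on $\varepsilon$ is optimal for $d\ge4$, already when $n=1$. We recall the degree argument behind [5, 6]. For $t\in[1/2,1]$, an $\varepsilon$-minimizer of $x^4/4-t^3x$ lies within $\sqrt{8\varepsilon}$ of $t$. An algorithm with $N$ operations outputs a single rational function $p(t^3)/q(t^3)$ on some interval of length $2^{-O(N)}$, where $\deg p,\deg q\le2^N$ and $|q|=1$. The polynomial $p(t^3)-tq(t^3)$ has a coefficient of modulus one, yet is bounded by $(2^N+1)\sqrt{8\varepsilon}$ on that interval. Lagrange interpolation gives $\log(1/\varepsilon)=O(N2^N)$.

**Remark 3.3.** When $m=0$, Theorem 2.1 is not needed. Optimizing over $Q$ is then a continuous knapsack problem. In (3.3) one may drop the half-space constraint of $Q$, which leaves only two-sided bounds. If these are feasible, scaled least squares satisfies them within a factor $\lesssim1$, and this suffices in Lemma 3.6.

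### 3.3. Application to separable problems

In flow and allocation problems, costs such as $x^3$ or $x^5$ are convex only on the feasible range. DNP handles them after a small change.

**Corollary 3.1.** *The conclusions of Theorem 3.1 hold for $f(x)=\sum_i p_i(x_i)$, where $\deg p_i\le d$ and $p_i''(x_i)\ge0$ for all $x\in P$.*

*Proof.* Normalize as before. For $x\in P$, replace the gauge by the weighted maximum norm

$$\|h\|_{x,\mu}:=\max_i\max_{2\le k\le d}\big(|p_i^{(k)}(x_i)h_i^k|/(k!\,\mu)\big)^{1/k}.$$

Then $|f_k(x;h)|\le n\mu\|h\|_{x,\mu}^k$. If $x\in\mathcal L(\mu)$, each of the $n$ summands of $D_{x^*}(x-x^*)$ lies in $[0,\mu]$. The proof of Lemma 2.1 3) applies to each coordinate, where it needs convexity only between $x_i^*$ and $x_i$.

We use diagonal frames. In place of Lemma 2.2, multiply or divide each column by $K$ until its gauge at $x$ lies in $(1/K,1]$. Lemmas 2.3 and 3.1 use only these facts and convexity on $P$, so they remain valid.

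Replace (R1) by the following condition: for each $i$, a single degree $k_i$ attains the maximum defining the gauge of the $i$th coordinate vector at $x^*$, for all scales in $[2^{-T}\mu,2^T\mu]$. The maximizing degree changes fewer than $d$ times per coordinate, so Lemma 3.3 still holds.

Under this condition, the $i$th summand of $\phi$ is an affine function plus $\sum_{k\ge2}\alpha_k(y_i-y_i^*)^k$, where $1\lesssim|\alpha_{k_i}|\lesssim1$. Comparing degrees at the two ends of the interval gives $|\alpha_k|\lesssim2^{-T/d}\le\delta$ for $k\ne k_i$.

Replace the deflation step as follows. Write the $i$th summand as $\sum_k\pi_ky_i^k$, and find the largest $k$ with $|\pi_k|>\tau$. If $k\ge3$, set $\bar y_i=-\pi_{k-1}/(k\pi_k)$. Otherwise set $\bar y_i=0$.

At a regular scale, this $k$ equals $k_i$ for large $C$. If $k_i\ge3$, then $|\bar y_i-y_i^*|\lesssim\delta$. If $k_i=2$, the derivative of the summand is affine up to coefficients $\lesssim\delta$. Hence $|\bar y|\lesssim1$ and $[\partial_{y^*-\bar y}\phi]\lesssim\delta$, which replaces Lemma 3.5. The proofs of Lemma 3.6 and Theorem 3.1 are unchanged. ∎

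## 4. Exact Decision Problems

Now let the data be rational, with total encoding length $L$. Convexity is promised, either on $\mathbb R^n$ or in the sense of Corollary 3.1. No bounds $H$ and $R$ are given. We consider two questions.

- **Threshold:** is there $x\in P$ with $f(x)\le0$?
- **Comparison:** given two instances that attain their minima $f_1^*$ and $f_2^*$, is $f_1^*\le f_2^*$?

**Theorem 4.1.** *Fix $d\ge4$.*

1. *Using Theorem 2.1, both problems are solvable in polynomial time with a PosSLP oracle.*
2. *Comparison is PosSLP-hard, even for strongly convex quartics over half-spaces.*

*Thus Comparison and PosSLP are polynomial-time Turing equivalent.*

*Proof.* 1) We use two known facts.

- Consider a nonempty set defined over the reals by a first-order formula of length $L^{O(1)}$, with bounded degrees and a bounded number of quantifier blocks. It contains a point of norm at most $2^{2^{\mathrm{poly}(L)}}$ [22, Chapters 13–14].
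- A computation on binary inputs with polynomially many unit-cost arithmetic operations and comparisons, using only rational constants, can be simulated in $\mathrm P^{\mathrm{PosSLP}}$ [13].

For Comparison, apply the first fact to the two sets of minimizers and to $\{t:t(f_1^*-f_2^*)=1\}$. This gives $R=2^{2^{\mathrm{poly}(L)}}$ such that both instances have a minimizer in $[-R,R]^n$, and their optimal values are equal or differ by at least $1/R$. Compute $R$ by repeated squaring and solve both instances with $\varepsilon=1/(4R)$. This takes $L^{O(1)}$ operations and determines the answer.

For Threshold, the first fact lets us intersect $P$ with a cube of doubly exponential size without changing the answer. If the intersection is empty, the answer is no. Otherwise the minimum on it is defined by a formula of polynomial length, since the radius is defined by repeated squaring. The same separation argument then determines its sign.

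2) We simulate the circuit with very small signals, in the spirit of the reduction for recursive Markov chains in [23]. Let a straight-line program of length $\ell$ compute an integer $Z$. Replacing $Z$ by $2Z-1$, we may assume $Z\ne0$.

Let $r^t$ list the constant $r_0=1$ and the first $t$ results. Then $r^t=q_t(r^{t-1})$ for a homogeneous quadratic map $q_t$. It sends each old entry $r_i$ to $r_0r_i$, and its new entry is $r_ir_j$ or $r_0(r_i\pm r_j)$. For $-J<t\le0$, let $q_t$ be the squaring of a scalar. In the variables $x=(x^{-J},\dots,x^\ell)$, put

$$f(x):=\tfrac12\|x\|_2^2+\tfrac14\|x\|_2^4-\gamma x^{-J}-\gamma\sum_{t>-J}\langle x^t,q_t(x^{t-1})\rangle.$$

Take $\gamma\le1/4$ to be a sufficiently small inverse polynomial in $J+\ell$. The Hessian of the cubic term then has norm at most $\|x\|_2$. Hence $\nabla^2f(x)\succeq(1+\|x\|_2^2-\|x\|_2)\,\mathrm{Id}\succeq\frac34\mathrm{Id}$, and the unconstrained minimizer $x$ satisfies $\|x\|_2\le2\gamma$.

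Put $\sigma:=\gamma/(1+\|x\|_2^2)$, $q_{-J}:=1$ and $x^{\ell+1}:=0$. Stationarity gives

$$x^t=\sigma q_t(x^{t-1})+e^t,\qquad\|e^t\|_2\le\|x^t\|_2\,\|x^{t+1}\|_2.$$

By induction, $x^t>0$ for $t\le0$. Also $\|x^t\|_2\le\|x^{t-1}\|_2^2$ for $t>-J$. Therefore $\|x^t\|_2\le\eta:=2^{-2^J}$ for $t\ge0$.

Define the positive numbers $\kappa_0:=x^0$ and $\kappa_t:=\sigma\kappa_{t-1}^2$, and let $\Delta_t:=\|x^t/\kappa_t-r^t\|_2$. Then $\Delta_0=0$. The entries of $r^t$ are at most $2^{2^\ell}$ in absolute value. So there is $\Gamma=2^{2^{O(\ell)}}$, independent of $J$, such that

$$\Delta_t\le\Gamma(\Delta_{t-1}+\eta)\qquad\text{whenever }\Delta_{t-1}\le1.$$

For a suitable $J=O(\ell)$, induction gives $\Delta_\ell\le(2\Gamma)^\ell\eta<1$. The last coordinate of the minimizer therefore has the sign of $Z$.

By strict convexity, $Z>0$ exactly when the minimum of $f$ with this coordinate nonnegative is at most its minimum with this coordinate nonpositive. ∎

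## 5. Conclusion

A safeguarded Newton pursuit on a thresholded support, applied at a deflated point, solves convex polynomial programs of fixed degree at a cost polynomial in the dimension and doubly logarithmic in the accuracy. The dependence on the accuracy matches the lower bound of Renegar and Hochbaum, and it identifies the complexity of exact comparison.

The results count unit-cost operations and do not bound the bit length of intermediate numbers. The exponents depend on $d$ and have not been optimized, and the algorithm has not been tested numerically. We have not shown that Threshold is PosSLP-hard. The extension to convex polynomial constraints also remains open.

## References

[1] L. A. Végh, A strongly polynomial algorithm for a class of minimum-cost flow problems with separable convex objectives, SIAM J. Comput. 45 (2016).

[2] B. Cui, H. Li, X. Miao, Extending Tardos's theorem to separable convex quadratic programming, arXiv:2610.07465 (2026).

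[3] OpenAI, Strongly polynomial linear programming, preprint, github.com/openai/math (November 24, 2026).

[4] Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations, arXiv:2612.15390 (2026).

[5] J. Renegar, On the worst-case arithmetic complexity of approximating zeros of polynomials, J. Complexity 3 (1987).

[6] D. S. Hochbaum, Lower and upper bounds for the allocation problem and other nonlinear optimization problems, Math. Oper. Res. 19 (1994).

[7] M. Grötschel, L. Lovász, A. Schrijver, Geometric Algorithms and Combinatorial Optimization, Springer, 1988.

[8] D. S. Hochbaum, J. G. Shanthikumar, Convex separable optimization is not much harder than linear optimization, J. ACM 37 (1990).

[9] J. Renegar, On the computational complexity of approximating solutions for real algebraic formulae, SIAM J. Comput. 21 (1992).

[10] Y. Ye, Combining binary search and Newton's method to compute real roots for a class of real functions, J. Complexity 10 (1994).

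[11] L. Slot, D. Steurer, M. Wiedmer, Hesse's redemption: efficient convex polynomial programming, arXiv:2511.03440 (2025).

[12] S. Zhou, Gradient projection Newton pursuit for sparsity constrained optimization, arXiv:2205.04580 (2022).

[13] E. Allender, P. Bürgisser, J. Kjeldgaard-Pedersen, P. B. Miltersen, On the complexity of numerical analysis, SIAM J. Comput. 38 (2009).

[14] J. Bruna, A. Nagel, S. Wainger, Convex hypersurfaces and Fourier transforms, Ann. of Math. 127 (1988).

[15] H. Schulz, Convex hypersurfaces of finite type and the asymptotics of their Fourier transforms, Indiana Univ. Math. J. 40 (1991).

[16] B. Awerbuch, R. Kleinberg, Online linear optimization and adaptive routing, J. Comput. System Sci. 74 (2008).

[17] X. Allamigeon, D. Dadush, G. Loho, B. Natura, L. A. Végh, Interior point methods are not worse than simplex, arXiv:2206.08810 (2022).

[18] S. A. Vavasis, Y. Ye, A primal-dual interior point method whose running time depends only on the constraint matrix, Math. Program. 74 (1996).

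[19] A. Leykin, J. Verschelde, A. Zhao, Newton's method with deflation for isolated singularities of polynomial systems, Theoret. Comput. Sci. 359 (2006).

[20] J. Abbott, Quadratic interval refinement for real roots, ACM Commun. Comput. Algebra 48 (2014).

[21] K. Etessami, A. Stewart, M. Yannakakis, A polynomial time algorithm for computing extinction probabilities of multitype branching processes, SIAM J. Comput. 46 (2017).

[22] S. Basu, R. Pollack, M.-F. Roy, Algorithms in Real Algebraic Geometry, 2nd ed., Springer, 2006.

[23] K. Etessami, M. Yannakakis, Recursive Markov chains, stochastic grammars, and monotone systems of nonlinear equations, J. ACM 56 (2009).
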